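\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\def\Z{{\mathbb Z}}
\def\CC{{\mathcal C}}
\def\HH{{\mathcal H}}
\def\WY{{\mathcal{WY}}}
\def\kn{{\mathbf k}}
\def\sx{{\mathsf x}}
\def\sy{{\mathsf y}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title{Topological rigidity of H\'enon attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For H\'enon maps at the Wang--Young parameters near $(a,b)=(2,0)$ with $b>0$,
two strange attractors are homeomorphic if and only if some iterates of the two
maps are conjugate on them. Every homeomorphism between the attractors is
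asymptotic, in backward time, to a unique such conjugacy. Each homeomorphism
type is shared by only finitely many conjugacy classes, and infinitely many
homeomorphism types occur.
\end{abstract}

\maketitle

\section{Introduction}

Inverse limits of unimodal maps owe much of their interest to their role as
models for the attractors of the H\'enon maps
$F_{a,b}(\sx,\sy)=(1+\sy-a\sx^2,b\sx)$. The model is exact when the quadratic map
has an attracting cycle and $b$ is small~\cite{BH}. The central question about
these spaces has been whether the space remembers the map. For tent maps this is
the Ingram conjecture, proved by Barge, Bruin and \v{S}timac~\cite{BBS} with the
help of a distinguished ray which accumulates on the core. Published results for
the cores alone require assumptions on the critical orbit~\cite{ABC,BrS}. The
strange attractors of Benedicks and Carleson~\cite{BC} and of Wang and
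Young~\cite{WY} have no isolated ray, and have a Cantor set of critical points.
Boro\'nski and \v{S}timac showed that they are inverse limits of trees with dense
branch points, and of no simpler trees~\cite{BS1}, and developed a kneading
theory for their dynamics~\cite{BS2}. We know of no result on their
classification up to homeomorphism, nor of a proof that two of them differ.

Here we answer the question for these attractors, up to passing to iterates. We
write $\WY$ for the set of Wang--Young parameters close to $(2,0)$ with $b>0$
(see Convention~\ref{conv}). It has positive Lebesgue measure and accumulates
at~$(2,0)$.

\begin{theorem}\label{main}
Let $F\colon\Lambda\to\Lambda$ and $F'\colon\Lambda'\to\Lambda'$ be H\'enon maps
with parameters in~$\WY$, restricted to their attractors.
\begin{enumerate}[(a)]
\item $\Lambda$ and $\Lambda'$ are homeomorphic if and only if $F^p$ is
topologically conjugate to $F'^q$ for some $p,q\ge1$. In particular, the topology
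of $\Lambda$ determines the entropy of $F$ up to a rational factor.

\item For every homeomorphism $h\colon\Lambda\to\Lambda'$ there is a unique
conjugacy $H$ between positive iterates of $F$ and $F'$ such that
$d(F'^{-n}h(x),F'^{-n}H(x))\to0$ uniformly as $n\to\infty$.

\item The powers of $F$ have finite index in the group of homeomorphisms
of~$\Lambda$ which commute with some positive iterate of~$F$.

\item For each $F$, the maps $F'$ for which $\Lambda'$ is homeomorphic
to~$\Lambda$ fall into finitely many conjugacy classes. Infinitely many
homeomorphism types occur.
\end{enumerate}
\end{theorem}

The proof depends on a feature which tent map inverse limits lack. There, all of
the arcs which cross the critical point are folded at the same place. In
$\Lambda$, each has its own turning point. Theorem~\ref{key} converts this into a
rigidity statement: a path which stays close to an unfolded arc for all forward
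time coincides with that arc. The second ingredient is a holonomy invariant
length on arcs, which plays the part of the metric on flat arcs of Boyland, de
Carvalho and Hall~\cite{BCH}, and which relates the scales of two homeomorphic
attractors. The two are combined in an induction on scale (Lemma~\ref{step}) to
show that suitable maps $F'^{-n'}hF^n$ form an equicontinuous family, from which
$H$ is extracted. We do not prove that $p=q=1$ can be taken in~(a), which would
be the exact analog of the Ingram conjecture. Part~(d) limits the possible
failure.

Several ideas come from elsewhere. Straightening a homeomorphism by composing
with the dynamics is familiar from the rigidity of substitution tiling
spaces~\cite{BSw,Kw}. The length is a variant of a construction of Milnor and
Thurston~\cite{MT}, and we count laps in the manner of Hofbauer~\cite{Ho}. The
branches of Section~\ref{sec:branches} are a version of the monotone branches
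of~\cite[\S9]{WY}, and Lemma~\ref{strand} has antecedents in the study of
subcontinua in~\cite{BBD,BB}.

\section{Basic geometry and notation}

We take $F=F_{a,b}$ with $(a,b)\in[a_0,a_1]\times(0,b_0]$ and $a_1<2$. The
constants $\delta<1/100$, $\rho<1$ and $K$ below do not depend on $b$. Once
$\delta$ is fixed, $[a_0,a_1]$ can be chosen as close to $2$ as we wish, and then
$b_0$ as small as we wish. The map $F$ sends into itself a region $R_0$, bounded
by two horizontal segments at height $O(b)$ and by two arcs near $\sx=\pm1$. Let
$R_k=F^k(R_0)$, let $\partial_hR_k$ be the $F^k$-image of the horizontal
segments, and put $\theta_k=b^{(k+1)/10}$. Let $W$ be the unstable manifold of
the fixed point $X$ near $(1/2,0)$.

\begin{theorem}[Wang \& Young]\label{WY}
For each small $b$ there is a positive measure set of values of $a$ for which
$\Lambda=\bigcap_kR_k$ is the closure of $W$ and the following hold.
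\begin{enumerate}[(W1)]
\item For each $k\ge0$ there are finitely many disjoint rectangles
$Q^{(k)}\subseteq R_k$, each bounded by two vertical segments and two arcs of
$\partial_hR_k$ of slope $O(b)$. Their widths are comparable to $\rho^k$ and
their heights are at most~$\theta_k$. The only $Q^{(0)}$ is
$R_0\cap\{|\sx|\le\delta\}$. Each component of $Q^{(k)}\cap R_{k+1}$ stretches
across $Q^{(k)}$ and contains one $Q^{(k+1)}$, and all $Q^{(k+1)}$ arise in this
way.

\item Each horizontal side of each $Q^{(k)}$ carries one \emph{critical point}.
The points of $\CC=\bigcap_k\bigcup Q^{(k)}$ are also called critical. All
critical points in $Q^{(k)}$ lie within $\theta_k$ of its vertical midline. Let
$d_\CC(x)$ be the horizontal distance from $x$ to the midline of the last
$Q^{(k)}$ containing it (of $Q^{(0)}$ if there is none), with $d_\CC=0$ on $\CC$.
Then $d_\CC(F^jz)\ge K^{-j}$ for every critical point $z$ and every $j\ge1$.

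\item An arc of $\partial_hR_k$ which contains no forward image of a critical
point contains at most one critical point.

\item If $\omega$ is a subarc, of length $r$, of a horizontal side of some
$Q^{(k)}$, then $F^t(\omega)$ has horizontal extent at least $\delta$ for some
$t\le K(1+|\log r|)$.

\item For $z\in\CC$, the point $F(z)$ lies on a curve $\sx=\psi(\sy)$ crossing
$R_0$, with $|\psi'|\le K$, whose $j$th image has length at most $(Kb)^{j+1}$.

\item $\Lambda$ is the union of closed sets $\Lambda_0$ and $\Lambda_1$ with
intersection $\CC$. A point of $\Lambda\setminus\CC$ is in $\Lambda_0$ or
$\Lambda_1$ according as it is to the left or right of the midline which defines
$d_\CC$. Each set $\bigcap_{n\in\Z}F^{-n}(\Lambda_{s_n})$ contains at most one
point.
\end{enumerate}
\end{theorem}

For (W1) and (W2) see \cite[Theorems 1.1 and 1.8, and \S4]{WY}; we have weakened
the estimates $O(b^{k/2})$ and $O(b^{k/4})$ to $\theta_k$. Statement (W3) is part
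of the description of monotone segments in \cite[\S9]{WY}, and (W6) is
\cite[Theorem~1.6]{WY} (see also \cite[\S2 and \S4]{BS2}). Statement (W4) is the
standard growth of free segments to a definite size, and (W5) is the standard
stable curve through a point with exponentially growing derivative: see
\cite{BC,BY,WY}.

\begin{definition}[Codes, strips, and basic arcs]
A \emph{code} of $x\in\Lambda$ is a sequence $(s_n)_{n\in\Z}$ with
$F^n(x)\in\Lambda_{s_n}$ for all $n$. We call $(s_n)_{n<0}$ a \emph{past} and
$(s_n)_{n\ge0}$ a \emph{future} of $x$. The futures of a set are those of its
points, and its \emph{$n$-prefixes} are the words of length $n$ which begin them.
Futures, and words of equal length, carry the unimodal order: $u\prec v$ if, at
the first place where they differ, $u$ has a $0$ preceded by an even number of
$1$s, or a $1$ preceded by an odd number of $1$s. The \emph{kneading sequence}
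$\kn(z)$ of $z\in\CC$ is the future of $F(z)$.

For a word $w$ of length $i\ge0$, the \emph{strip} $\Lambda_w$, of
\emph{depth}~$i$, is the set of points with a past ending in $w$. A \emph{basic
arc} is a non-degenerate continuum in $\Lambda$ whose points have a common past.
A continuum in $\Lambda$ is \emph{large} if it has futures beginning with $000$
and with $1000$.
\end{definition}

By (W2), an orbit meets $\CC$ at most once. So a point has either one code, or
two which differ in a single place. By (W6), points whose codes agree on a long
window about $0$ are close. The next result is the necessity half of
\cite[Theorem~1.1]{BS2}.

\begin{theorem}[Boro\'nski \& \v{S}timac]\label{BS}
If $x\in W$ and $z\in W\cap\CC$ have a common past which contains a $0$, then
every future of $F(x)$ is $\preceq\kn(z)$.
\end{theorem}

After Section~\ref{sec:branches} we use the geometry only through the following
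statement.

\begin{theorem}\label{props}
There is an integer $B$ such that, for each sufficiently large integer~$A$, the
following hold when $b$ is small enough.
\begin{enumerate}[(P1)]
\item Every kneading sequence begins with $10000$.

\item If $x\in\Lambda$ and $z\in\CC$ lie in a common strip of depth $i\ge0$, then
the $A(i+1)$-prefixes of $F(x)$ are $\preceq$ that of $F(z)$.

\item If $i$ is large and $\Lambda_w\ne\emptyset$ has depth $i$, then there is a
basic arc in $W$ whose past agrees with $w$ in the last $i/2$ places, and which
has all of the $Ai$-prefixes of $\Lambda_w$.

\item Every non-degenerate continuum $P\subseteq\Lambda$ has a large iterate. If
$P$ meets both $\CC$ and $F^j(\CC)$, where $j\ge1$, then $F^{Bj}(P)$ is large.

\item If $\gamma$ and $\gamma'$ are disjoint large basic arcs, then there are a
symbol $e$ and points $z\in\CC\cap F(\gamma\cap\Lambda_e)$ and
$z'\in\CC\cap F(\gamma'\cap\Lambda_e)$ with $\kn(z')\succ\kn(z)$.
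\end{enumerate}
\end{theorem}

\begin{convention}\label{conv}
We fix $A$ sufficiently large in terms of $B$, and reduce $b_0$ so that
Theorem~\ref{props} applies. $\WY$ is the union of the resulting parameter sets
over a sequence of rectangles approaching $(2,0)$. From Section~\ref{sec:arcs}
onwards, $c$ and $C$ denote positive constants, varying from line to line, which
depend only on $B$ unless we indicate otherwise. We omit integer parts, and do
not distinguish a path from its image.
\end{convention}

\section{Branches}\label{sec:branches}

In this section $K_1,K_2,K_3$ and $T$ are independent of $A$ and $b$, and $b$ is
small in terms of all of these. Note that $F$ is $5$-Lipschitz on $R_0$.

\subsection{Cores}
The \emph{core} of $Q^{(k)}$, of \emph{generation} $k$, is the part within
$\theta_k$ of its midline. A point of $R_k$ which is in no core of generation $k$
has a \emph{side}, $0$ or $1$, given by its position relative to the midline of
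the last $Q^{(l)}$ with $l\le k$ which contains it (of $Q^{(0)}$ if there is
none). Since $\theta_l$ is much less than the width of $Q^{(l+1)}$, the side is
locally constant, and on $\Lambda$ it is the symbol given by (W6). Call a set
\emph{wide} if it meets both $\{\sx\le-0.999\}$ and $\{\sx\ge0.999\}$.

\begin{lemma}\label{core}
Let $S\subseteq R_k$ be a continuum which meets a core of generation~$k$.
\begin{enumerate}[(a)]
\item $d_\CC\le K_1(\diam S+\theta_k)$ on $S$.
\item Given $r>0$ there is $K_2$ such that, for small $b$, if
$\diam S\ge r^{k+1}$ then $F^t(S)$ is wide for some $t\le K_2(k+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), put $D=\diam S+\theta_k$, and let $Q^{(l)}$, $l\le k$, be the last
rectangle which contains the core and has width greater than $10D$ (if there is
none, the claim is trivial). Since $S\subseteq R_l$ is connected and does not
reach the vertical sides of $Q^{(l)}$, it lies in $Q^{(l)}$. If $l<k$ then
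$Q^{(l)}$ has width $O(D)$. If $l=k$ then $S$ is within $D$ of its midline, and
the midlines of the later rectangles inside it are within $2\theta_k$ of this
one. In both cases $d_\CC=O(D)$ on~$S$.

For (b), $S\cap Q^{(k)}$ contains a continuum of horizontal extent at least
$r_1^{k+1}$, with $r_1$ independent of $b$. Apply (W4) to the arc of the upper
side of $Q^{(k)}$ which lies above it. For the resulting $t=O(k+1)$ we have
$5^t\theta_k<\delta/4$, so $F^t(S)$ has horizontal extent at least $\delta/2$. A
fixed iterate of $1-2\sx^2$ maps every subinterval of $[-1,1]$ of length
$\delta/4$ onto $[-1,1]$. Since $(a,b)$ is close to $(2,0)$, the same iterate of
$F$ makes $F^t(S)$ wide.
\end{proof}

If $Z$ is a core of generation $k$, then $F^j(Z)$ has diameter at most
$4\cdot5^j\theta_k$ and contains a point at which $d_\CC\ge K^{-j}$. So, by
Lemma~\ref{core}~(a),
\begin{equation}\label{young}
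F^j(Z)\text{ meets no core of generation }k+j\quad\text{for }1\le j\le3A^2(k+1).
\end{equation}

\subsection{Following a word}
Let $M_0$ be the part of $R_0$ between the two arcs of the stable manifold of $X$
which cross $R_0$ near $\sx=\pm\sqrt3/2$. These arcs are the \emph{ends} of
$M_0$, and their iterates never meet $Q^{(0)}$. If $x\in\Lambda$ and
$F(x)\in\Lambda_1$, then $x\in M_0$. Since $a_1<2$, there is $T$ such that any
$T$ consecutive symbols of a code include a~$1$. We fix a wide basic arc
$\gamma_0\subseteq W$ whose past is $\cdots1110$, namely the image of most of the
left half of the nearly horizontal arc of $W$ through~$X$.

\begin{definition}[Branches]
Let $u_0u_1\cdots$ be a future of a point of $\Lambda\cap M_0$. We define discs
$M_k\subseteq R_k$, each consisting of two ends and a part bounded by two arcs of
$\partial_hR_k$ which join them, for as long as the ends meet no core of
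generation~$k$. The two arcs contain no forward images of critical points, since
these lie in the ends. So, by (W3), $M_k$ contains at most one core $Z$ of
generation~$k$, and $Z$ separates the ends. If there is no such core, then $M_k$
has side $u_k$ and we put $M_{k+1}=F(M_k)$. Otherwise $M_{k+1}$ is the image of
the union of $Z$ with the part of $M_k$ on side $u_k$, and $F(Z)$ is a new end,
\emph{born at generation $k$}. An end born at generation $k$ is \emph{young} for
the next $3A^2(k+1)$ steps.
\end{definition}

By \eqref{young}, the construction continues while all such ends are young. By
induction on $k$:
\begin{enumerate}[(i)]
\item $F^k(x)\in M_k$ for every $x\in\Lambda\cap M_0$ with prefix
$u_0\cdots u_{k-1}$; and
\item a subarc of $\gamma_0$ with this prefix is mapped by $F^k$ to an arc in
$M_k$ which joins the ends.
\end{enumerate}
Indeed, if $M_k$ contains a core, then the arc in (ii) has a point of $\CC$ in
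the core, and we keep the part between the retained end and the first such point.

Let $\Lambda_w\ne\emptyset$, where $w=w_{-i}\cdots w_{-1}$. A \emph{start} is a
time $s$ with $w_{s+1}=1$, so that $F^s(\Lambda_w)\subseteq M_0$. From a start we
follow the word $w_s\cdots w_{-1}$, so that $M_k$ belongs to time $s+k$.

\begin{lemma}\label{start}
If $i\ge10T$, there is a start $s\in[-i,-i/2]$ for which all ends remain young
until time $2Ai$, whichever future of $\Lambda_w$ is followed after time~$0$.
\end{lemma}

\begin{proof}
Ends born at generations $k$ with $k+1>i/A$ are young for long enough. Say that a
start $s\le-i/2$ \emph{fails at $k$} if $k+1\le i/A$ and an end born at generation
$k$, at time $\tau=s+k$, is still an end $L=\min(3A^2(k+1),-\tau)$ steps later.
We need a start which does not fail.

Suppose that $s$ fails at $k$, and let $z$ be a point of $\CC$ in the core which
gave rise to the end. For $1\le j<L$, the symbol of $F^j(z)$ is $w_{\tau+j}$. Let
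$s'\in(\tau,\tau+T]$ be the next start. By (i), the orbit of $z$ follows the
branches of $s'$ until time $\tau+L$. Suppose that $s'$ fails at $k'$, and put
$\tau'=s'+k'$ and $j=\tau'-\tau\le k'+T$.

We claim that $\tau'+t_1>\tau+L$, where $t_1=K_2(k'+1)+1$. If not, let $S$ be the
$F^{-t_1}$-image of the branch of $s'$ at time $\tau'+t_1$. It is a continuum in
$R_{k'}$ which contains both a core of generation $k'$ and $F^j(z)$. By (W2) and
Lemma~\ref{core}~(a), $\diam S\ge r^{k'+1}$ for a constant $r$; this is the value
of $r$ from which $K_2$ is chosen. Hence $F^t(S)$ is wide for some $t<t_1$. But
$F^t(S)$ lies in a set with a single side, together perhaps with a core, which is
a contradiction.

Therefore $L\le K_3(k'+1)\le K_3i/A$. Since $-\tau\ge i/3$ and $A$ is large, it
follows that $L=3A^2(k+1)$, and then that $k'+1\ge2(k+1)$. Now begin with the
earliest start, and after each failure pass to the next start as above. A failure
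at $k$ advances the start by at most $T(k+1)$. The numbers $k+1$ at least double
and are at most $i/A$. So the total advance is at most $2Ti/A<i/4$, and the
process ends at a start $s\le-i/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{props}}
(P1) holds because $(a,b)$ is close to $(2,0)$. For (P3), use the start given by
Lemma~\ref{start}. By (ii), the basic arc $\gamma\subseteq W$ obtained at time
$0$ has every $2Ai$-prefix of $\Lambda_w$. If $z\in\Lambda_w\cap\CC$, then $z$
and a point $z_\gamma\in\gamma\cap\CC$ lie in the unique core of the branch at
time $0$. By \eqref{young}, their kneading sequences agree in the first $2Ai$
places. Theorem~\ref{BS}, applied to $\gamma$, now gives (P2) for $i\ge10T$. For
smaller $i$, (P2) is trivial unless $F(x)\in\Lambda_1$. In that case $x$ and $z$
lie in $M_0$, and the same argument applies with the start $0$, because all ends
are young for $3A^2$ steps.

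A wide continuum in $\Lambda$ is large. A large continuum meets $\CC$, so that
its image is large by (P1). By (W6), some iterate of a non-degenerate continuum
meets $\CC$, and Lemma~\ref{core}~(b) applies to this iterate for large $k$. If
$P$ meets $\CC$ and $F^j(\CC)$, it applies with $k=j$, by (W2) and
Lemma~\ref{core}~(a). This gives~(P4).

For (P5), note that basic arcs are arcs, by Corollary~\ref{arc} below, which uses
only (P2). Both $\gamma$ and $\gamma'$ cross $\{|\sx|\le0.8\}$, and we choose
crossing subarcs. Their portions in $\{0.3\le\pm\sx\le0.8\}$ which abut the
boundary of $\{|\sx|\le0.8\}$ are mapped across $V=\{|\sx|\le0.2\}$. From the
formula for $F$, vertical order is preserved on the right and reversed on the
left. So for one choice of $e$ we obtain arcs
$\omega\subseteq F(\gamma\cap\Lambda_e)$ and
$\omega'\subseteq F(\gamma'\cap\Lambda_e)$ crossing $V$, with $\omega'$
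above~$\omega$. Let $z\in\omega\cap\CC$ and $z'\in\omega'\cap\CC$.

The preimage of the curve of (W5) through $F(z)$ is the graph
$\sy=a\sx^2+\psi(b\sx)-1$. It passes through $z$, and is above $R_0$ at
$\sx=\pm0.2$. It therefore meets $\omega'$ in two distinct points, one of which,
$y$, is not~$z'$. By (W2), (W5) and Lemma~\ref{core}~(a), the $j$th image of the
curve meets no core of generation $j$, so that $F(y)$ has future $\kn(z)$. Since
$y$ and $z'$ have a common past, (P2) gives $\kn(z)\preceq\kn(z')$. Equality
would give $y$ and $z'$ a common code, contrary to~(W6). \qed

\section{Basic arcs and levels}\label{sec:arcs}

\subsection{The futures of a continuum}

\begin{lemma}\label{ivt}
Let a continuum $P$ and a point $y$ lie in a common strip of depth $i\ge0$.
Suppose that a future $v$ of $y$ lies between two futures of $P$, but is not a
future of $P$. Then, for some $k\ge0$, $v$ agrees with a future of a point of
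$P\cap F^{-k}(\CC)$ in the first $k+1+A(i+k+1)$ places.
\end{lemma}

\begin{proof}
The points of $P$ with a future $\prec v$, and those with a future $\succ v$,
form non-empty closed sets which cover $P$. A common point $x$ has two futures,
$w0\kn(z)$ and $w1\kn(z)$, where $w$ has length $k$ and $z=F^k(x)\in\CC$. As $v$
lies between them, it is $w0v'$ or $w1v'$ with $v'\succ\kn(z)$. Now apply (P2) to
$F^k(y)$ and~$z$.
\end{proof}

The same argument shows that if a point in a strip of depth $i$ has two different
$n$-prefixes, with $n\le Ai$, then these are consecutive among the $n$-prefixes
of the strip. Letting $i\to\infty$, we see that futures give each basic arc a
linear order in which rays are closed. Hence:

\begin{corollary}\label{arc}
A basic arc is an arc, along which futures are monotone. It contains at most one
point of $\CC$.
\end{corollary}

\begin{definition}[Laps and flat arcs]
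A \emph{lap of order $n$} of a basic arc is a subarc consisting of all of its
points with a given $n$-prefix. Its $F^n$-image is a basic arc. An arc is
\emph{flat} if it is a finite union of basic arcs.
\end{definition}

Let $Y_k$ be the set of sequences which agree with a future of $F^{-k}(\CC)$ in
the first $(A+1)(k+1)$ places. By (P2), two points of $\CC$ in a strip of depth
$k$ have kneading sequences which agree in $A(k+1)$ places. So $Y_k$ is a union
of at most $2^{k+1}$ cylinders. Lemma~\ref{ivt} with $i=0$ says that a future of
$\Lambda$ between two futures of a continuum $P$ is a future of $P$, unless it
lies in $Y_k$ for some $k$ with $P\cap F^{-k}(\CC)\ne\emptyset$.

\subsection{Levels}

\begin{definition}[Level]
The \emph{level} $\lev(P)\in\Z\cup\{\pm\infty\}$ of a continuum $P$ is the
supremum of the integers $n$ for which $F^{-n}(P)$ is large.
\end{definition}

Let $U$ be the compact set of points with a future which begins with neither
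$0100$ nor $1100$. By (P1), $U$ is disjoint from~$\CC$.

\begin{lemma}\label{level}
There is $\epsilon_0>0$, depending on $F$, for which the following hold.
\begin{enumerate}[(a)]
\item If $x\in U$ and $d(x,y)\le\epsilon_0$, then $x$ and $y$ both lie in
$\Lambda_0\setminus\CC$ or both lie in $\Lambda_1\setminus\CC$.
\item A continuum within Hausdorff distance $\epsilon_0$ of a large continuum has
level at least $-2$.
\item $\diam P_n\to0$ if and only if $\lev(P_n)\to-\infty$.
\item A path of level at least $n$ has, through any given parameter, a subpath of
level $n$ or $n+1$.
\item If $P$ meets $F^j(\CC)$ and $F^{j'}(\CC)$, where $j<j'$ are integers, then
$\lev(P)\ge j-B(j'-j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds by compactness. If $P$ is close to a large continuum, then $P$ and
$F(P)$ meet $\CC$ by (a), so that $F^2(P)$ is large by (P1). This gives (b).
Part~(c) follows from (b), (P4), and compactness of the space of continua.
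For~(d), enlarge an interval about the parameter until the level first
reaches~$n$. By~(b), it is then less than $n+2$. Part (e) is (P4) applied to
$F^{-j}(P)$.
\end{proof}

\begin{lemma}\label{strand}
If $D\ge0$, then every path of level at least $-D$ contains a basic arc of level
at least $-D$.
\end{lemma}

\begin{proof}
By Lemma~\ref{level}~(d) we may assume that the path $P_0$ has level $-D$ or
$1-D$. We construct continua $P_0\supseteq P_1\supseteq\cdots$, all with the same
$(D+4)$-prefixes, such that $P_j$ lies in a strip of depth $j$. Their
intersection is then the required arc. If $P_{j-1}$ does not meet $F^j(\CC)$, put
$P_j=P_{j-1}$.

Otherwise $Q=F^{-j}(P_{j-1})$ meets $\CC$, and has level at most $1-D-j$. If $Q$
meets $F^l(\CC)$ with $l\ne0$, then Lemma~\ref{level}~(e) gives
$(B+2)|l|\ge D+j$, and hence $A|l|\ge n:=D+j+3$. In particular $Q$ lies in a
strip of depth $i$ with $A(i+1)\ge n$. Choose $x\in Q$ so that $F(x)$ has the
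least $n$-prefix of $F(Q)$. Let $Q'$ be the component containing $x$ of a set
$Q\cap\Lambda_e$ which contains~$x$. Then $Q'$ contains a point $z\in\CC$, and by
(P2) $F(z)$ has the greatest $n$-prefix of $F(Q)$. If $F(Q')$ meets
$F^{-k}(\CC)$, then $A(k+1)\ge n$. So by Lemma~\ref{ivt} with $i=0$, $F(Q')$ has
all of the $n$-prefixes of $F(Q)$. Put $P_j=F^j(Q')$.
\end{proof}

\section{The length of flat arcs}

\subsection{Construction}
Call a sequence \emph{golden} if it does not contain $00$. The forward orbit of a
point with a golden future stays in~$U$.

\begin{lemma}\label{golden}
A large basic arc has every golden future.
\end{lemma}

\begin{proof}
If a basic arc $\gamma$ has futures beginning with $00$ and $1000$, then
$F(\gamma\cap\Lambda_1)$ is a large basic arc. If $\gamma$ is large, then
$F(\gamma\cap\Lambda_0)$ has futures beginning with $00$ and $1000$. So every
golden word is a prefix, and the result follows by compactness.
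\end{proof}

Let $N_n$ be the number of $n$-prefixes of $\Lambda$, and
$\lambda=\lim N_n^{1/n}$. The entropy of $F$ is $\log\lambda$, and
$\phi\le\lambda\le2$, where $\phi$ is the golden ratio. Since $N_n$ is
submultiplicative, $Z_\zeta=\sum N_n\zeta^n$ tends to infinity as
$\zeta\uparrow1/\lambda$. Let $\nu$ be the Parry measure on golden sequences,
which gives mass at most $C\phi^{-L}$ to each cylinder of length $L$. For
$0.4\le\zeta<1/\lambda$, define a probability measure on $\{0,1\}^{\mathbb N}$ by
\begin{equation}\label{mdef}
m_\zeta(E)=\frac1{Z_\zeta}\sum_{n\ge0}\zeta^n\int\#\{w: wu\in E\}\,d\nu(u),
\end{equation}
where $w$ runs over the $n$-prefixes of $\Lambda$. For a cylinder $E$ of length
$L$, the terms with $n\ge L$ contribute at most $\zeta^L$, and each of the others
at most $C\phi^{-L}$. Hence
\begin{equation}\label{cyl}
m_\zeta(E)\le C(2/3)^L.
\end{equation}
Let $m(E)$ be the limit of $m_\zeta(E)$ as $\zeta\uparrow1/\lambda$ along a fixed
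ultrafilter.

\begin{definition}[Length]
For a basic arc $\gamma$, we write $m_\zeta(\gamma)$ for the measure of its set
of futures, and define its \emph{length} $|\gamma|\le1$ to be the limit of
$m_\zeta(\gamma)$. Both are extended additively to flat arcs.
\end{definition}

If $\gamma\subseteq\Lambda_e$, then \eqref{mdef} gives
$m_\zeta(\gamma)=\zeta m_\zeta(F(\gamma))+O(1/Z_\zeta)$. Therefore
$|F(\Gamma)|=\lambda|\Gamma|$ for every flat arc $\Gamma$.

\subsection{Length and level}

\begin{lemma}\label{length}\
\begin{enumerate}[(a)]
\item A basic arc $\gamma$ of level less than $-L$ has
$m_\zeta(\gamma)\le C(0.9)^L$. Hence $\lev(\gamma)\ge-C\log(2/|\gamma|)$.
\item Every flat arc $\Gamma$ has $|\Gamma|\ge c\lambda^{\lev(\Gamma)}$.
\item If $\gamma$ is a basic arc, then $F^n(\gamma)$ contains at least
$c\lambda^n|\gamma|$ large basic arcs with disjoint interiors for all
sufficiently large $n$, and for all $n\ge0$ if $\gamma$ is large.
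\end{enumerate}
\end{lemma}

\begin{proof}
For (a), Lemma~\ref{level}~(e) shows that the times $k\le L-3B$ for which
$\gamma$ meets $F^{-k}(\CC)$ are at least $3$ apart. So $\gamma$ has at most
$C2^{L/3}$ prefixes of length $L$, and \eqref{cyl} applies.

For the other parts, let $\ell_n$ be the number of $n$-prefixes of a basic arc
$\gamma$, let $T_n=\#(\gamma\cap F^{-n}(\CC))$, and let $L_n$ be the number of
laps of order $n$ with large $F^n$-image. Then $\ell_n\le1+\sum_{k<n}T_k$.
Consider a lap of order $n$ which meets $F^{-n}(\CC)$. If it has an endpoint in
$F^{-j}(\CC)$ with $n-10<j<n$, then by (P4) and Lemma~\ref{strand} it contains a
lap counted by $L_{n+10B}$. Otherwise each of its endpoints is an endpoint of
$\gamma$ or is counted by some $T_j$ with $j\le n-10$. Hence
\begin{equation}\label{renew}
T_n\le L_{n+10B}+2+2\sum_{j\le n-10}T_j.
\end{equation}
As $2\zeta^{10}/(1-\zeta)<1/2$, it follows that
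$\sum\ell_n\zeta^n\le C(1+\sum L_n\zeta^n)$.

Suppose that $\gamma$ is large. By Lemma~\ref{ivt}, every future of $\Lambda$ is
a future of~$\gamma$, or begins with $000$ or $1000$, or lies in some $Y_k$. So,
for $n\ge4$,
\[
N_n\le\ell_n+N_{n-3}+N_{n-4}+\sum_{k\ge0}2^{k+1}N_{n-(A+1)(k+1)},
\]
where terms with negative index are zero. Since $A$ is large,
\begin{equation}\label{half}
\lambda^{-3}+\lambda^{-4}+\sum_{k\ge0}2^{k+1}\lambda^{-(A+1)(k+1)}<\frac12,
\end{equation}
and hence $Z_\zeta\le C+2\sum\ell_n\zeta^n\le C(1+\sum L_n\zeta^n)$. By
Lemma~\ref{golden} we have $Z_\zeta m_\zeta(\gamma)\ge\sum L_n\zeta^n$. Thus
$|\gamma|\ge c$, and (b) follows from Lemma~\ref{strand} and scaling.

For any $\gamma$ we now have $L_n\le C\lambda^n|\gamma|$, so that \eqref{renew}
gives $\ell_n\le C(\lambda^n|\gamma|+1.5^n)$ by induction. For the values of $n$
in (c), this is at most $C\lambda^n|\gamma|$. The $F^n$-images of the laps have
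lengths at most $1$, with sum $\lambda^n|\gamma|$. So at least
$\lambda^n|\gamma|/2$ of them have length at least $c$. By (a) and
Lemma~\ref{strand}, each of these contains a large basic arc after $C$ further
iterates. This proves (c), as $L_n\ge1$ for all $n$ when $\gamma$ is large.
\end{proof}

In particular, basic arcs have positive length, and a basic arc is short if and
only if it has small diameter.

\begin{corollary}\label{apriori}
For every homeomorphism $h\colon\Lambda\to\Lambda'$ there is $C_h$ such that
$(\lambda')^{\lev(h(\Gamma))}\le C_h\max(|\Gamma|,1)$ for every flat arc
$\Gamma\subseteq\Lambda$.
\end{corollary}

\begin{proof}
If $\lev(h(\Gamma))\ge n\ge0$, then by Lemmas~\ref{strand} and~\ref{length},
$h(\Gamma)$ contains at least $c(\lambda')^n$ large arcs with disjoint interiors.
Their $h$-preimages have diameters, and hence lengths, bounded below.
\end{proof}

\section{Forward expansivity on arcs}

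\begin{theorem}\label{key}
Let $\alpha$ be an injective path whose image is a basic arc, and let $\beta$ be
any path in $\Lambda$. If $d(F^n\alpha(t),F^n\beta(t))\le\epsilon_0$ for all $t$
and all $n\ge0$, then $\alpha=\beta$.
\end{theorem}

\begin{proof}
We are free to restrict the parameter interval and to apply $F$ to both paths,
provided that $\alpha$ remains a basic arc. By Lemma~\ref{level}~(a),
\begin{equation}\label{match}
F^n\alpha(t)\text{ has the golden future }u\iff F^n\beta(t)\text{ has the future }u.
\end{equation}

Suppose that $\alpha\ne\beta$. We may assume that the two images are disjoint
and, by (P4) and Lemma~\ref{strand}, that the image $\gamma$ of $\alpha$ is
large. Replacing $\gamma$ twice by $F(\gamma\cap\Lambda_1)$, we may assume that
it has futures beginning with $0000$ and $10000$. Then $\beta$ is large by
Lemma~\ref{level}~(a), and so contains a large basic arc~$\gamma'$. Let $e$, $z$
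and $z'$ be given by (P5), and choose $t^*$ with $F\beta(t^*)=z'$.

Since $\beta(t^*)\in U$, we have $\alpha(t^*)\in\Lambda_e$. Since $z'\in\CC$, we
have $F\alpha(t^*)\notin U$. So, on the large basic arc $F(\gamma\cap\Lambda_e)$,
the point $F\alpha(t^*)$ lies in the subarc from $z$ to the point with future
$01^\infty$, or in the subarc from $z$ to the point with future $1^\infty$.
Restrict to this subarc, apply $F$ once more, and parameterize by length. We now
have the following situation: $\alpha\colon[0,x_0]\to\Lambda$ is a basic arc of
unit speed with $\alpha(0)=F(z)$; its greatest future is $\kn(z)$; the point
$\alpha(x_0)$ has a golden future; and $\beta(t^*)=F(z')$, where $0\le t^*<x_0$
and $\kn(z')\succ\kn(z)$.

For a sequence $v$, let $\xi(v)$ be the $m$-measure of the set of futures of
$\alpha$ which are $\succ v$. Then $\xi=t$ on the futures of $\alpha(t)$, and
$\xi(\kn(z'))=0$. Call $x\in(t^*,x_0]$ an \emph{anchor} if $\alpha(x)$ and
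$\beta(x)$ have a common future. By \eqref{match}, $x_0$ is an anchor. We will
show that if $x$ is an anchor, then $t^*<x/4$ and there is another anchor in
$[x/4,x/2]$.

\medskip

The path $\beta[t^*,x]$ meets $F(\CC)$. If it also meets $F^{-k}(\CC)$, then its
level is at least $-(B+1)(k+1)$. Lemmas~\ref{level}~(b) and~\ref{length}~(b) then
give $x\ge c\lambda^{-(B+1)(k+1)-2}$, so that $k+1\ge c\log(2/x)$. Let $Y$ be the
union of the $Y_k$ over all such $k$. By \eqref{cyl}, and since $A$ is large,
$m_\zeta(Y)\le\eta:=(x/2)^{cA}$ for all~$\zeta$. We claim that if
$t^*\le t\le t'\le x$, and $v$ and $v'$ are futures of $\beta(t)$ and
$\beta(t')$, then
\begin{equation}\label{lip}
|\xi(v)-\xi(v')|\le t'-t+\eta.
\end{equation}
Let $E$ be the set of futures of $\alpha$ between $v$ and $v'$ which are not in
$Y$. By Lemma~\ref{ivt}, they are futures of $\beta[t,t']$. They belong to
distinct points, since a point of $\beta[t,t']$ with two futures has both in $Y$.
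So, for golden $u$, distinct elements $wu$ of $E$ with $w$ of length $n$ occur at
distinct parameters. By \eqref{match} and the injectivity of $\alpha$, these
parameters give distinct futures $w'u$ of $\alpha[t,t']$, with $w'$ of length
$n$. By \eqref{mdef}, $m_\zeta(E)\le m_\zeta(\alpha[t,t'])$, and \eqref{lip}
follows.

Applying \eqref{lip} to $[t^*,x]$ gives $t^*\le\eta<x/4$. Applying it to
$[t^*,t]$ and to $[t,x]$ gives
\begin{equation}\label{near}
|\xi(v)-t|\le\eta\quad\text{for every future $v$ of $\beta(t)$ with }t\in[t^*,x].
\end{equation}
By Lemmas~\ref{length}~(a) and~\ref{strand}, there is $n\le C\log(2/x)$ such that
$\alpha[x/4,x/2]$ has a lap of order $n$ with large $F^n$-image. Let $w$ be its
prefix, and let $\alpha(t)$ be its point with future $w1^\infty$. The point with
future $1^\infty$ divides a large basic arc into two parts of level at least
$-3$. So $\alpha(t)$ divides the lap into two parts of length at least
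$c\lambda^{-n-3}$, which exceeds $\eta$ because $A$ is large. By \eqref{near},
the futures of $\beta(t)$ begin with $w$. By \eqref{match}, they continue with
$1^\infty$. So $t$ is an anchor, as required.

It follows that $t^*=0$, and that there are anchors $x_j\to0$. The common futures
of $\alpha(x_j)$ and $\beta(x_j)$ converge to $\kn(z)$, which is therefore a
future of $\beta(0)=F(z')$. This contradicts $\kn(z')\ne\kn(z)$.
\end{proof}

Below, the distance between two paths is the uniform distance.

\begin{corollary}\label{finite}
There are $\epsilon_1>0$, and for each $r>0$ an integer $J(r)$, depending on $F$,
with the following property. Let $\alpha$ be an injective path of level at least
$n\ge0$, and let $\beta$ be a path with $d(\alpha,\beta)\le\epsilon_1$. Then
$d(F^{-n}\alpha,F^{-n}\beta)$ is at most $\epsilon_0$, and is at most $r$ if
$n\ge J(r)$.
\end{corollary}

\begin{proof}
It is enough to find $J=J(r)$ such that, if $\alpha$ is injective and large and
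$d(F^j\alpha,F^j\beta)\le\epsilon_0$ for $1\le j\le J$, then
$d(\alpha,\beta)\le r$. For we can then choose $\epsilon_1$ so that
$\epsilon_1$-close points remain $\epsilon_0$-close for $J(\epsilon_0)$ iterates,
and use induction on $n$.

Suppose that there are counterexamples $\alpha_J,\beta_J$ for all $J$, at
distance more than $r$ at parameters $t_J$. For $1\le D\le J$ and any parameter
interval $I$, Lemma~\ref{level}~(b) shows that
\begin{equation}\label{follow}
\lev(\alpha_J(I))<-D-2\quad\text{implies}\quad\lev(\beta_J(I))<-D.
\end{equation}
Fix a large $D_0$, and restrict to an interval containing $t_J$ on which
$\alpha_J$ has level $-D_0$ or $1-D_0$. For large $J$ both paths then have
diameter less than $r/3$, so that they are at least $r/3$ apart. By
Lemma~\ref{strand} we can restrict further, so that $\alpha_J$ is a basic arc of
level at least $-D_0$. Parameterize it on $[0,1]$ proportionally to length.

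By Lemma~\ref{length} the $\alpha_J$ are equicontinuous, and by \eqref{follow} so
are the $\beta_J$. Pass to limits $\alpha$ and $\beta$ along a subsequence on
which the pasts converge. Then $\alpha$ is a monotone path in a basic arc. It is
constant on no interval, by Lemma~\ref{length}~(a), and so is injective.
Theorem~\ref{key}, applied to $F\alpha$ and $F\beta$ on an interval where
$F\alpha$ is a basic arc, contradicts the separation of the two paths.
\end{proof}

\begin{corollary}\label{local}
If $f\colon\Lambda\to\Lambda$ is continuous and within $\epsilon_1$ of the
identity, then $F^{-n}fF^n\to\mathrm{id}$ uniformly as $n\to\infty$. If $f$ also
commutes with a positive iterate of $F$, then it is the identity.
\end{corollary}

\begin{proof}
For $x$ in the dense set $W$, apply Corollary~\ref{finite} to an arc
$\alpha\subseteq W$ of level at least $n$ through $F^n(x)$, with $\beta=f\alpha$.
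\end{proof}

\section{Homeomorphisms between attractors}

\subsection{Shadows}

\begin{lemma}\label{shadow}
Let $\sigma$ be large, and let $\alpha_1,\alpha_2$ be paths of level at most
$\sigma$. Suppose that a point of $\alpha_1$ and a point of $\alpha_2$ have codes
which agree on $[-3\sigma,0)$. Then there are $s\in[2\sigma,3\sigma]$, a basic
arc $\gamma\subseteq W$, and paths $\beta_1,\beta_2$ in $F^s(\gamma)$ with the
following property. For each $j$, each $t$, and each code of $\alpha_j(t)$, some
point of $F^s(\gamma)$ has a code which agrees with it on $[-s,1000\sigma]$, and
a code which agrees with a code of $\beta_j(t)$ on $[-s,1000\sigma]$.
\end{lemma}

\begin{proof}
Put $q=\sigma/10B$. By Lemma~\ref{level}~(e), the integers $l>2\sigma$ for which
a given $\alpha_j$ meets $F^l(\CC)$ are at least $10q$ apart. So for one of
$s=2\sigma$, $2\sigma+q$, $2\sigma+2q$, neither path meets $F^l(\CC)$ for any
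$l\in(s,s+q]$. The paths $F^{-s}\alpha_j$ then lie in a common strip of depth
$q$. Let $\gamma$ be the arc given by (P3) for this strip, and let
$n=Aq/2>1003\sigma$.

List the $n$-prefixes of $\gamma$ in order, as $u_1,\dots,u_r$. The closed sets
$I_l$ of parameters at which $F^{-s}\alpha_j$ has prefix $u_l$ cover the
parameter interval. The paths and $\gamma$ lie in a common strip of depth $q/2$.
So, by the observation after Lemma~\ref{ivt}, $I_l\cap I_{l'}=\emptyset$ when
$|l-l'|>1$. A partition of unity gives a continuous function $\chi$, with values
in $[1,r]$, such that $|\chi-l|\le1$ on $I_l$. Compose $\chi$ with a monotone map
$[1,r]\to\gamma$ which sends each $l$ to a point with prefix $u_l$, and then with
$F^s$. The resulting path $\beta_j$ is as required, since the parts of $\gamma$
with consecutive prefixes intersect.
\end{proof}

\subsection{Equicontinuity}
We now consider two maps $F$ and $F'$, and choose $\epsilon_0$, $\epsilon_1$ and
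$J$ to serve for both. Note that $\log\lambda/\log\lambda'\le3/2$.

\begin{definition}[Modulus]
An integer $i$ is an \emph{$\epsilon$-modulus} for $g\colon\Lambda\to\Lambda'$ if
$d(g(x),g(y))\le\epsilon$ whenever $x$ and $y$ have codes which agree on $[-i,i]$.
\end{definition}

Sufficiently close points lie in cylinder sets which intersect. So a family of
maps with a common $\epsilon$-modulus for each $\epsilon$ is equicontinuous.

\begin{lemma}\label{step}
Given $F$, $F'$, $C_0$, and $0<\epsilon\le\epsilon_1/2$, there is $i_*$ such that
the following holds for all $i\ge i_*$. Suppose that a homeomorphism
$g\colon\Lambda\to\Lambda'$ satisfies the two conditions below, and that $g^{-1}$
satisfies their analogs.
\begin{enumerate}[(a)]
\item $(\lambda')^{\lev(gF^s(\gamma))}\le C_0\lambda^s$ for every basic arc
$\gamma\subseteq W$ and every $s\ge-i_*$.
\item There is $k\ge i_*$ such that $d(F'^kg(x),F'^kg(y))\le\epsilon$ whenever
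$x$ and $y$ have codes which agree on $[-i/100,5i]$.
\end{enumerate}
Then $i/2$ is an $\epsilon$-modulus for $g$ and for $g^{-1}$.
\end{lemma}

\begin{proof}
If $\sigma\ge i/200$, then (b) shows that the paths of Lemma~\ref{shadow} satisfy
\begin{equation}\label{close}
d(F'^kg\alpha_j,F'^kg\beta_j)\le2\epsilon\le\epsilon_1.
\end{equation}

We first show that if an arc $\alpha$ has level at most $0$, then $g\alpha$ has
level less than $n=i/20$. Apply Lemma~\ref{shadow} with
$\alpha_1=\alpha_2=\alpha$ and $\sigma=i/200$. By (a), $\lev(g\beta_1)\le i/40$
if $i_*$ is large. If $\lev(g\alpha)\ge n$, then \eqref{close} and
Corollary~\ref{finite} show that $F'^{-n}g\beta_1$ is $\epsilon_0$-close to the
large path $F'^{-n}g\alpha$. Then $\lev(g\beta_1)\ge n-2$, which is a
contradiction. The same statement holds for $g^{-1}$.

Now let $x_1$ and $x_2$ have codes which agree on $[-i/2,i/2]$. By (P3) and
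continuity we may assume that they lie in $W$. Put $\sigma=i/10$, and choose arcs
$\alpha_j\subseteq W$ of level $\sigma-1$ or $\sigma$, with $\alpha_j(t_j)=x_j$.
By the previous paragraph, applied to $g^{-1}$, the arcs $g\alpha_j$ have
positive level. Let $\beta_j$ be given by Lemma~\ref{shadow}. If
$i_*\ge J(\epsilon/3)$, then \eqref{close} and Corollary~\ref{finite} give
\[
d(g(x_j),g\beta_j(t_j))\le\epsilon/3\qquad(j=1,2).
\]

Put $D=i_*/2$. The codes of $x_1$ and $x_2$ agree on $[-s,D)$. So $\beta_1(t_1)$
and $\beta_2(t_2)$ are joined by the $F^s$-images of at most three laps of
$\gamma$ of order $s+D$. Each of these is the $F^{-D}$-image of a basic arc in
$W$. By (a) and Lemma~\ref{level}~(c), its $g$-image has diameter at most
$\epsilon/9$ if $i_*$ is large. Hence $d(g(x_1),g(x_2))\le\epsilon$. The argument
for $g^{-1}$ is the same.
\end{proof}

\subsection{Proof of Theorem~\ref{main}~(a) and~(b)}
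Let $h\colon\Lambda\to\Lambda'$ be a homeomorphism. For integers $u\ge0$, put
$n_u=\lfloor u/\log_2\lambda\rfloor$ and
$n'_u=\lfloor u/\log_2\lambda'\rfloor$, and
\[
g_u=F'^{-n'_u}\,h\,F^{n_u}.
\]
We show that the maps $g_u$, and their inverses, are equicontinuous. By
Corollary~\ref{apriori}, there is $C_0$ such that $g_u$ and $g_u^{-1}$ satisfy the
inequality of Lemma~\ref{step}~(a) for all $s\ge-u$. Given
$\epsilon\le\epsilon_1/2$, take $i_*$ from that lemma. Choose $i>i_*$ so large
that $i/100$ is an $\epsilon$-modulus for $g_u^{\pm1}$ for all $u\le i_*+1$. We
show by induction that $i$ is an $\epsilon$-modulus for every $g_u^{\pm1}$.

Let $u>i_*+1$, and put $v=\max(u-2i,0)$, $l=n_u-n_v$, and $k=n'_u-n'_v\ge i_*$.
Then $F'^kg_u=g_vF^l$. If $v>0$ then $[l-i,l+i]\subseteq[0,5i]$, and if $v=0$
then $[l-i/100,l+i/100]\subseteq[-i/100,5i]$. In either case the modulus for
$g_v$ gives condition (b) of Lemma~\ref{step} for $g_u$. The same holds for
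$g_u^{-1}$, and the lemma completes the induction.

By the Arzel\`a--Ascoli theorem, along a subsequence $g_u$ converges uniformly to
a homeomorphism $G$, and $g_u^{-1}$ to $G^{-1}$. Choose late terms $g$ and
$F'^{-q}gF^p$ of the subsequence, with $p,q\ge1$, so that both $G^{-1}g$ and
$f=F^{-p}g^{-1}F'^qg$ are within $\epsilon_1$ of the identity. For large $u$ we
have $g_u=F'^{-n'}gF^n$, where $n\to\infty$ with $u$. By Corollary~\ref{local},
\[
g_u^{-1}F'^qg_u=F^{-n}g^{-1}F'^qgF^n=F^p\,(F^{-n}fF^n)\longrightarrow F^p.
\]
Hence $G^{-1}F'^qG=F^p$. This proves (a), the converse being trivial.

Corollary~\ref{local} also gives $d(F^{-n}G^{-1}g(x),F^{-n}(x))\to0$ uniformly.
Since $G$ conjugates $F^p$ to $F'^q$, it follows that
$d(F'^{-n}g(x),F'^{-n}G(x))\to0$ uniformly. So if $g=g_u$, then
$H=F'^{n'_u}GF^{-n_u}$ is as in (b). Suppose that $H_1$ and $H_2$ both have the
properties in (b). The entropies determine $p/q$, so we may take the same $p$ and
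$q$ for both. Then
\[
d(H_1(x),H_2(x))=d(F'^{-qn}H_1F^{pn}(x),F'^{-qn}H_2F^{pn}(x))\to0,
\]
so that $H_1=H_2$. \qed

\section{Finiteness}

\subsection{Distortion of length}
Let $\HH$ be the group of homeomorphisms of $\Lambda$ which commute with some
positive iterate of $F$. In this section we consider only arcs whose points are
uniformly backward asymptotic to a periodic point. They include the arcs of $W$,
they are permuted by $\HH$, and they are flat because periodic orbits
avoid~$\CC$. For $\Psi\in\HH$, define
\[
\Delta(\Psi)=\sup\{\lambda^{-j}|\Psi F^j(\gamma)|: j\in\Z,\ \gamma\text{ a basic arc}\}.
\]
Then $\Delta(F^k\Psi F^l)=\lambda^{k+l}\Delta(\Psi)$.

\begin{lemma}\label{distort}
For all $\Psi\in\HH$, we have $\Delta(\Psi)<\infty$ and
$\Delta(\Psi)\Delta(\Psi^{-1})\le C$.
\end{lemma}

\begin{proof}
Let $\Psi$ commute with $F^p$, and write $\Delta=\Delta(\Psi)$. For large $n$,
the arc $\Psi F^{pn}(\Gamma)=F^{pn}\Psi(\Gamma)$ contains at least
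$c\lambda^{pn}|\Psi(\Gamma)|$ large arcs with disjoint interiors, by
Lemma~\ref{length}~(c). Their $\Psi$-preimages have lengths bounded below. So
$|\Psi(\Gamma)|/|\Gamma|$ is bounded, and $\Delta<\infty$. Replacing $\Psi$ by
some $\Psi F^j$, we may assume that there is a basic arc $\gamma$ with
$|\Psi(\gamma)|\ge3\Delta/4$.

Let $\gamma'$ be any large basic arc. By Lemma~\ref{ivt}, each point $x\in\gamma$
has a common future with a point $x'\in\gamma'$, unless it lies in one of the
laps of $\gamma$ determined by $000$, by $1000$, or by a cylinder of some $Y_k$.
Apart from countably many points, the map $x\mapsto x'$ is injective. There is
$n_0$, independent of $x$, such that $F^n\Psi(x)$ and $F^n\Psi(x')$ are
$\epsilon_0$-close for all $n\ge n_0$. For these $n$, if one of the two points
has a golden future then the other has the same future. So \eqref{mdef} gives
\[
m_\zeta(\Psi(\gamma))\le m_\zeta(\Psi(\gamma'))+\sum_\omega m_\zeta(\Psi(\omega))+O(1/Z_\zeta),
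\]
where $\omega$ runs over the exceptional laps.

If $\omega$ has order $L$, then $\lev(\Psi(\omega))+L$ is bounded above, by
Corollary~\ref{apriori} and the commutation with $F^p$. Since $\Psi(\gamma)$ is
flat, Lemma~\ref{length}~(a) shows that the sum converges uniformly in $\zeta$.
Moreover $|\Psi(\omega)|\le\Delta\lambda^{-L}$. Passing to the limit and using
\eqref{half}, we obtain $|\Psi(\gamma')|\ge\Delta/4$.

Applying this to the large basic arcs in $F^{pn}(\Gamma)$ given by
Lemma~\ref{length}~(c), we get $|\Psi(\Gamma)|\ge c\Delta|\Gamma|$ for every arc
$\Gamma$. Hence $\Delta(\Psi^{-1})\le C/\Delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}~(c) and~(d)}
Each coset $\langle F\rangle\Psi$ contains an element $g$ with
$1\le\Delta(g)<\lambda$. Let $\HH_0$ be the set of such elements. If $g\in\HH_0$,
then the maps $g_n=F^{-n}gF^n$, $n\in\Z$, form a finite subset of~$\HH_0$. By
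Lemmas~\ref{distort} and~\ref{length}~(b), they and their inverses satisfy
Lemma~\ref{step}~(a), with a constant $C_0$ which does not depend on $g$.

Given $\epsilon\le\epsilon_1/2$, take $i_*$ from Lemma~\ref{step}. Suppose that
$i\ge i_*$ is an $\epsilon$-modulus for all of the $g_n^{\pm1}$. Since
$F^{2i}g_n=g_{n-2i}F^{2i}$, condition (b) of that lemma holds with $k=2i$, and so
$i/2$ is also an $\epsilon$-modulus for all of them. Repeating this, we find that
$i_*$ is an $\epsilon$-modulus for $g^{\pm1}$. So the elements of $\HH_0$ and
their inverses are equicontinuous. If $\HH_0$ were infinite, it would contain
distinct elements $g$ and $\tilde g$ with $\tilde g^{-1}g$ within $\epsilon_1$ of
the identity, contrary to Corollary~\ref{local}. This proves (c).

By (c), some positive iterate of $F$ generates a central subgroup of finite index
in~$\HH$. The transfer then gives a homomorphism $\tau\colon\HH\to\mathbb Q$ with
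$\tau(F)=1$, and each bounded set has finite preimage under $\tau$. If $\Lambda'$
is homeomorphic to $\Lambda$, then by (a) $F'$ is conjugate to a homeomorphism
$\Phi$ of $\Lambda$ with $\Phi^q=F^p$. Thus $\Phi\in\HH$, and
$\tau(\Phi)=p/q=\log\lambda'/\log\lambda\in(0,3/2]$. So there are only finitely
many possibilities for $\Phi$.

Finally, the entropy of each $F$ is less than $\log2$, because runs of $0$s have
bounded length. Given $l$, every kneading sequence begins with $10^{l+1}$ when
the parameters are close enough to $(2,0)$. The argument of Lemma~\ref{golden}
then shows that every sequence without $l$ consecutive $0$s is a future. So the
entropy tends to $\log2$ as $(a,b)\to(2,0)$ in $\WY$, and takes infinitely many
values. Each homeomorphism type accounts for only finitely many of them. \qed

\end{document}
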